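\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[breaklinks=true]{hyperref}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\g}{\widehat{\mathfrak{g}}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\Wfin}{\mathscr{W}_{\mathrm{fin}}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\on}{\operatorname}
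\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Coind}{\operatorname{Coind}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{pro}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{re}[subsubsection]{Remark}
\newtheorem{ex}[subsubsection]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Reduction of admissible representations]{The Drinfeld--Sokolov reduction of admissible representations for an arbitrary nilpotent element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sW$ be the affine W-algebra attached to a nilpotent element $f$ of a simple Lie algebra. We compute the Drinfeld--Sokolov reduction of every admissible highest weight module, in every cohomological degree, in terms of a finite W-algebra. Kac--Roan--Wakimoto conjectured that this reduction is always zero or irreducible. We show that their conjecture holds if and only if $f$ is principal in a Levi subalgebra, and that for every $f$ it holds under an integrality condition on the highest weight. This extends Dhillon's theorem for principal $f$.
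\end{abstract}

\maketitle

\section{Introduction}

\subsection{} A simple Lie algebra $\fg$, a nilpotent element $f\in\fg$ and a level $k$ determine a vertex algebra $\sW$, the affine W-algebra. It was constructed by Feigin--Frenkel \cite{ff} for principal $f$, and by Kac--Roan--Wakimoto \cite{krw} in general, as the cohomology of a BRST complex. The same complex may be formed with coefficients in any smooth module $M$ over the affine Lie algebra $\g$. Its cohomology groups are $\sW$-modules, which together form the Drinfeld--Sokolov reduction of $M$.

We are concerned with the reduction of the admissible modules of Kac--Wakimoto \cite{kw89}. This introduction recalls what is known about it. The precise results are in Section \ref{s:results}.

\subsection{} Suppose first that $f$ is principal. Frenkel--Kac--Wakimoto \cite{fkw} predicted that the reduction of an admissible module is either zero or a simple module placed in one cohomological degree. They made this prediction both for the functor above, called the plus reduction, and for a variant called the minus reduction. Arakawa \cite{a04}, \cite{a07} proved it for the minus reduction, and for the plus reduction in cases where that functor is exact. Dhillon \cite{dh} then proved it for the plus reduction and all its spectral flows, and found the correct degree.

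\subsection{} For general $f$, Conjecture 3.3B of Kac--Roan--Wakimoto \cite{krw} asserts that \emph{the plus reduction of an admissible module is zero or irreducible}.\footnote{The conjecture is stated for Lie superalgebras as well. We only consider Lie algebras.} Arakawa proved this for minimal $f$ \cite{a05}.

The closest work for other nilpotent elements concerns the minus reduction. If $f$ has a good even grading, Arakawa \cite{a11} showed that the minus reduction of a simple $\fg_0$-integrable highest weight module is controlled by its top component, which is a module over the finite W-algebra. Arakawa--van Ekeren \cite{ave} combined this with a theorem of Losev to study admissible $\fg_0$-integrable modules. At irrational levels, the simplicity of reductions of Weyl modules is studied by Creutzig--Dhillon--Nakatsuka \cite{cdn}.

Three difficulties separate these results from the conjecture. The plus reduction is not exact on Category $\OO$. Many nilpotent elements have no good even grading. Finally, on modules which are not $\fg_0$-integrable, even the finite dimensional analogue of the reduction can fail to be exact.

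\subsection{} In this paper we compute the plus reduction of every admissible module for every $f$, and we determine the nilpotent elements for which the conjecture is true. They are exactly those which are principal in a Levi subalgebra. In particular the conjecture holds in type $A$, and it fails for the subregular element of $G_2$.

\section{Statement of Results}\label{s:results}

\subsection{} We work over $\CC$. Fix a level $k\neq -h^\vee$ and a \emph{good grading} $\fg=\bigoplus_{j\in\frac12\ZZ}\fg_j$ for $f$. Thus $\fg_j$ is the $j$-eigenspace of $\ad x$ for some $x\in\fg$, we have $f\in\fg_{-1}$, and $\ad f:\fg_j\to\fg_{j-1}$ is injective for $j\geqslant\frac12$ and surjective for $j\leqslant\frac12$. The Dynkin grading is an example.

Let $\ft^f$ be a maximal toral subalgebra of $\fg_0\cap\fg^f$, and let $\ft\supset\ft^f$ be a Cartan subalgebra of $\fg_0$. The centralizer $\fl$ of $\ft^f$ is a Levi subalgebra in which $f$ is distinguished. The induced grading of $\fl$ is its Dynkin grading, and is by integers. The element $f$ is principal in a Levi subalgebra if and only if $\fl_0=\ft$.

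\subsection{} Let $\g=\fg[t^{\pm1}]\oplus\CC K$. A real root $a=\alpha+n\delta$ has finite part $\bar a=\alpha$ and root vector $e_a=e_\alpha t^n$. We regard it as the affine function $a(y)=\alpha(y)+n$ on $\ft_{\mathbb R}$. Each alcove $C$ determines a positive system, and a weight $\rho_C\in(\ft\oplus\CC K)^*$ equal to $1$ on its simple coroots.

For $\lambda\in(\ft\oplus\CC K)^*$ with $\lambda(K)=k+h^\vee$, write $L_C(\lambda)$ for the simple module with highest weight $\lambda-\rho_C$ relative to $C$. Changing $C$ amounts to twisting by the extended affine Weyl group, that is, to spectral flow.

A real root $a$ is \emph{integral} if $\langle\lambda,a^\vee\rangle\in\ZZ$, and the reflections in the integral roots generate the integral Weyl group $W_\lambda$. We say $\lambda$ is \emph{regular dominant} for $C$ if $\langle\lambda,a^\vee\rangle>0$ for all integral $a$ which are positive on $C$. This holds by definition if $L_C(\lambda)$ is admissible. In that case, for any alcove $D$, the orbit $W_\lambda\lambda$ contains a unique weight $\lambda_D$ which is regular dominant for $D$, cf. Lemma \ref{l:wall}.

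\subsection{} A \emph{base point} is an element $y\in x+\ft^f_\QQ$ at which no real root $a$ with $\bar a(x)=\frac12$ vanishes. It is \emph{generic} if the real roots vanishing at $y$ are just the $\alpha-\alpha(x)\delta$, for $\alpha$ a root of $\fl$. We call the pair $(C,y)$ \emph{compatible} if every real root $a$ which is positive on $C$ satisfies
\begin{equation}\label{e:compat}
\bar a(x)>0\ \Longrightarrow\ a(y)>0,\qquad\qquad \bar a(x)=0\ \Longrightarrow\ a(y)\geqslant0 .
\end{equation}
To such a pair we attach in Section \ref{ss:fock} the reduction functors $\Psi^i_{C,y}$, $i\in\ZZ$, from smooth $\g$-modules to $\sW$-modules.

\begin{ex}\label{e:plus}
Choose positive roots for $\fg$ on which $x$ is nonnegative, and let $C$ be the fundamental alcove. Then $(C,x)$ is compatible, and $\Psi^\bullet_{C,x}$ is the plus reduction of \cite{krw}.

It is customary to order the roots of $\fg_0$ using $\ft^f$. We say the triangular decomposition is \emph{adapted} if, in addition, there is $h_0\in\ft^f_\QQ$ which has centralizer $\fl$ and is nonnegative on the positive roots of $\fg_0$. Then for small rational $\epsilon>0$ the base point $y=x+\epsilon h_0$ is generic, $(C,y)$ is compatible, and $\Psi^\bullet_{C,y}$ is again the plus reduction.
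\end{ex}

\subsection{}\label{ss:data} Let $\fr\subset\g$ be spanned by $\ft$, $K$ and the $e_a$ with $a(y)=0$. This is a finite dimensional reductive Lie algebra, and $x$ defines on it a good $\ZZ$-grading for the nilpotent element $ft$. If $y$ is generic, then $\fr/\CC K\simeq\fl$. Put $\fn=\fr_{>0}$ and $\psi(ut^n)=\delta_{n,-1}(f|u)$. For an $\fr$-module $E$, the homology groups
\[
\sH_i(E):=H_i(\fn,E\otimes\CC_\psi)
\]
are modules over the finite W-algebra $\Wfin$ of $\fr$.

For a $\Wfin$-module $V$, we write $\bL(V)$ for the graded $\sW$-module which has top component $V$ and is both generated and cogenerated by it, cf. Section \ref{ss:LV}. It is simple if and only if $V$ is.

Finally, let $\lambda$ be regular dominant for $C$. Let $C'$ be the alcove nearest to $C$ among those whose closure contains $y$. Let $\bar L$ be the simple $\fr$-module with highest weight $\lambda_{C'}-\rho_{C'}$ relative to $C'$, and set
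\[
\ell:=\#\{\text{integral roots }a:\ a(C)<0<a(y)\}.
\]

\subsection{} Our main result is the following.

\begin{theo}\label{t:main}
Let $(C,y)$ be compatible, and let $\lambda$ be regular dominant for $C$. For every $i\in\ZZ$ there is an isomorphism of $\sW$-modules
\[
\Psi^{-\ell-i}_{C,y}\big(L_C(\lambda)\big)\simeq\bL\big(\sH_i(\bar L)\big).
\]
\end{theo}

Under an integrality condition the right-hand side is explicit.

\begin{theo}\label{t:simple}
Suppose further that $y$ is generic and that every root of $\fl_0$ is integral.
\begin{enumerate}
\item If $\alpha-\alpha(x)\delta$ is integral for some root $\alpha$ of $\fl$ with $\alpha(x)\neq0$, then $\Psi^\bullet_{C,y}(L_C(\lambda))=0$.
\item Otherwise the reduction is concentrated in degree $-\ell$, where it is a simple module $\bL(V)$. The space underlying $V$ is the finite dimensional simple $\fr_0$-module of highest weight $\lambda_{C'}-\rho_{C'}$.
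\end{enumerate}
\end{theo}

The integrality condition is empty if $f$ is principal in $\fl$. Then $\Wfin$ is the center of $U(\fr)$, and $V$ is the infinitesimal character of $\bar L$. For the plus reduction and arbitrary $f$, the condition holds for every admissible module on which $\fg$ acts locally finitely. Our last theorem shows that it cannot be dropped for any $f$ with $\fl_0\neq\ft$.

\begin{theo}\label{t:krw}
Fix $f$ and a good grading for it. The following are equivalent.
\begin{enumerate}
\item For every adapted triangular decomposition and every level, the plus reduction of every admissible highest weight module is zero or irreducible.
\item The element $f$ is principal in a Levi subalgebra.
\end{enumerate}
If (2) fails, there is a principal admissible counterexample to (1) at level $-h^\vee+h^\vee/q$ for every sufficiently large prime $q$.
\end{theo}

\begin{re}
Let $f$ be principal, so that $y=x$. If $(C,x)$ is not compatible, then $\alpha-\delta$ is positive on $C$ for some simple root $\alpha$. Its root vector acts locally nilpotently on $L_C(\lambda)$ and is not killed by $\psi$, so the reduction vanishes, by the argument of Lemma \ref{l:acyclic}. Hence Theorem \ref{t:simple} covers all spectral flows, and gives back the main theorem of \cite{dh}.\footnote{We read the dominance hypothesis of \cite{dh} as including regularity. The proof given there uses integrability along the simple integral roots, which requires it.} For other $f$ we make no claim about incompatible alcoves. For triangular decompositions which are not adapted, Theorem \ref{t:main} still applies with $y=x$.
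\end{re}

\subsection{} The proof of Theorem \ref{t:main} has two steps. We first move from $C$ to $C'$ one wall at a time. Each crossing leaves the reduction unchanged up to a shift, and takes a regular dominant simple module to another one. This is the idea of Dhillon \cite{dh}, who realized it in twisted affine Hecke categories, building on \cite{fg}. We realize it by Ore localization, as in \cite{ark} and \cite{ma}, which works equally well for odd gradings.

The module we arrive at has positive energy with respect to $y$. Following Arakawa \cite{a07}, \cite{a11}, we view it as the image of a map from an induced to a coinduced module. His argument needs the reduction to be exact, which is false here. We therefore replace $\bar L$ by the bimodule $U(\fr)/\on{Ann}\bar L$. On such bimodules the reduction is exact, and the relevant maps even split, so the conclusion survives tensoring with $\bar L$.

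The counterexamples come from Shapovalov elements in types $B_2$, $G_2$ and $D_4$. They spread to every non-principal distinguished element by parabolic induction.

\subsection{} Section \ref{s:prelim} collects preliminaries. Section \ref{s:walls} treats wall crossing, and Section \ref{s:pos} treats positive energy modules and proves Theorem \ref{t:main}. Theorems \ref{t:simple} and \ref{t:krw} are proved in Section \ref{s:krw}.

\section{Notation and preliminaries}\label{s:prelim}

\subsection{The BRST complex} The facts in this subsection are from \cite{krw} and \cite[Sections 1, 2 and 4]{kw04}.

\subsubsection{} The vertex superalgebra $\sC$ is the tensor product of the universal affine vertex algebra, free fermions $\varphi_\alpha,\varphi^\alpha$ for $\alpha(x)>0$, and free bosons $\Phi_\alpha$ for $\alpha(x)=\frac12$. We label their modes $\varphi_a$, $\varphi^*_{-a}$, $\Phi_a$ by real roots $a$ with $\bar a(x)>0$, and put $\Phi_a=0$ if $\bar a(x)\neq\frac12$. The nonzero brackets are $[\varphi_a,\varphi^*_{-a}]=1$ and $[\Phi_a,\Phi_b]=\psi([e_a,e_b])$. Writing $c_{ab}^c$ for the structure constants, the differential is
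\[
d=\sum_a\big(e_a+\psi(e_a)+\Phi_a\big)\varphi^*_{-a}-\frac12\sum_{a,b,c}c_{ab}^c\,\varphi_c\varphi^*_{-a}\varphi^*_{-b},
\]
and $\sW=H^0(\sC,d)$. We have
\begin{equation}\label{e:ehat}
\hat e_a:=[d,\varphi_a]=e_a+\psi(e_a)+T_a,\qquad[\hat e_a,\varphi_b]=\sum_c c_{ab}^c\varphi_c,
\end{equation}
where $T_a$ is the sum of $\Phi_a$ and an expression bilinear in the fermions.

\subsubsection{}\label{sss:kw} For $u\in\fg_{-j}$, $j\geqslant0$, there is a field $J^u$ which is the sum of $u$ and an expression bilinear in the fermions. The fields $J^u$, $\Phi_\alpha$, $\varphi^\alpha$ generate a vertex subalgebra $\sC^-$. We call them the \emph{generators}. Their conformal weights are $1+j$, $\frac12$, $\alpha(x)$, and so are at least $\frac12$. Call an element of $\sC^-$ \emph{decomposable} if it is a combination of normally ordered monomials, each of which contains a derivative or has at least two factors. The following hold.
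\begin{enumerate}
\item[(K1)] The bracket of modes of two generators of weights $w,w'$ is a combination of a scalar and of modes of generators of weight $w+w'-1$.
\item[(K2)] The differential preserves $\sC^-$, conformal weights and $\ft^f$-weights. Modulo decomposables it kills the $\varphi^\alpha$, and on the $J^u$ and $\Phi_\alpha$ it is given, up to signs, by $\ad f:\fg_{\leqslant0}\oplus\fg_{1/2}\to\fg_{<0}\simeq\on{span}(\varphi^\alpha)$. This map is onto, with kernel $\fg^f$.
\item[(K3)] $\sW$ is the space of cocycles of cohomological degree zero in $\sC^-$. For $u\in\fg^f_{-j}$ it contains an element $W^u$ of weight $1+j$ such that $W^u-J^u$ is decomposable \cite[Theorem 4.1]{kw04}.
\end{enumerate}
We let $u$ run over a basis of $\fg^f$ consisting of weight vectors for $x$ and $\ft^f$, and choose $W^u$ of the same $\ft^f$-weight as $u$.

\subsection{The reduction functors}\label{ss:fock}

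\subsubsection{} Fix a base point $y$. Give $e_a,\varphi_a,\varphi^*_a,\Phi_a$ the \emph{energy} $-a(y)$, and give $\ft\, t^n$ the energy $-n$. Energies lie in a discrete subgroup of $\QQ$. Since $\psi(e_a)\neq0$ forces $a(y)=0$, the differential has energy zero. The $n$th mode of a field of conformal weight $w$ and $\ft^f$-weight $\nu$ has energy $w-n-1-\nu(y-x)$. We speak of \emph{creation}, \emph{zero} and \emph{annihilation} modes according as the energy is positive, zero or negative. The $\Phi_\alpha$ have no zero modes.

Let $F_y$ be the Fock module for the bosons generated by a vector killed by the annihilation modes. For an alcove $C$, let $\Lambda_C$ be the Fock module for the fermions generated by a vector of degree zero killed by the $\varphi_a$ and $\varphi^*_a$ with $a(C)>0$. For a smooth $\g$-module $M$ of level $k$ we set
\[
\Psi^i_{C,y}(M):=H^i(M\otimes\Lambda_C\otimes F_y,d).
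\]
In Example \ref{e:plus}, both Fock modules are the vacuum modules.

\subsubsection{} A second normalization is more convenient in proofs. Let $\Lambda_y$ be generated by a vector of degree zero killed by the $\varphi_a$ with $a(y)>0$ and the $\varphi_a^*$ with $a(y)\geqslant0$. Put
\[
\sC(M):=M\otimes\Lambda_y\otimes F_y,\qquad\Psi^i_y(M):=H^i(\sC(M)).
\]
The energies in $\Lambda_y\otimes F_y$ are nonnegative, and each has finite multiplicity.

Suppose $(C,y)$ is compatible, and let $R$ be the number of real roots with $a(C)<0<a(y)$. By \eqref{e:compat} applied to $-a$, all of them have $\bar a(x)>0$. Applying the corresponding $\varphi_a$ to the generator of $\Lambda_C$ yields the generator of $\Lambda_y$. Hence
\begin{equation}\label{e:shift}
\Psi^i_{C,y}\simeq\Psi_y^{i+R}.
\end{equation}

\subsection{Finite W-algebras}\label{ss:fin} In the rest of this section, $\fr$ is any reductive Lie algebra with a good $\ZZ$-grading for a nilpotent element, which we denote by $f$. We put $\fn=\fr_{>0}$, $\psi=(f|-)$ and $U=U(\fr)$. For the algebra of Section \ref{ss:data} we always set $K=k$.

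\subsubsection{} Write $\fn_\psi=\{u+\psi(u):u\in\fn\}$ and $Q=U/\fn_\psi U$. Then $\Wfin=\on{End}_U(Q)$ acts on $\sH_i(E)=\on{Tor}_i^U(Q,E)$. A right $U$-module is \emph{Whittaker} if $\fn_\psi$ acts on it locally nilpotently. In the Kazhdan filtration of $U$, the space $\fr_{-j}$ has degree $1+j$. We use the following results. For the first two see \cite{sk}, \cite{gg}, and \cite{wa} for general good gradings.
\begin{enumerate}
\item[(F1)] The functor $S\mapsto\on{Hom}_U(Q,S)=S^{\fn_\psi}$ is an equivalence from Whittaker modules to right $\Wfin$-modules, with inverse $-\otimes_{\Wfin}Q$. Moreover $H^i(\fn_\psi,S)=0$ for $i>0$.
\item[(F2)] Under $Q\simeq U(\fr_{\leqslant0})$, the composition $\gr\Wfin\to\on{Sym}(\fr_{\leqslant0})\to\on{Sym}(\fr^f)$ is an isomorphism. Here the second map is induced by a graded projection $\fr_{\leqslant0}\to\fr^f$.
\item[(F3)] For the Dynkin grading, the finite dimensional simple $\Wfin$-modules whose Whittaker modules have a given annihilator form at most one orbit under the component group of the centralizer of $f$ \cite[Section 1.2]{lo}. In particular they have the same dimension.
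\end{enumerate}
For a left $U$-module $E$, let $E^\flat$ be the largest Whittaker submodule of the full dual $E^*$. Then $(E^\flat)^{\fn_\psi}=\sH_0(E)^*$.

\subsubsection{}\label{sss:bg} Let $M(\mu)$ and $L(\mu)$ be the Verma and simple modules of highest weight $\mu-\rho$, for any Borel subalgebra of $\fr$. Suppose $\mu$ is regular dominant, with integral root system $\Delta_\mu$ and integral Weyl group $W_\mu$. Then \cite{ja}
\begin{equation}\label{e:char}
\on{ch}L(\mu)=\sum_{w\in W_\mu}\on{sgn}(w)\on{ch}M(w\mu).
\end{equation}
By a Harish-Chandra bimodule we mean a finitely generated $U$-bimodule whose adjoint action is locally finite and semisimple. We use two theorems of Bernstein--Gelfand \cite[Theorems 5.9, 4.3 and 4.1]{bg}.
\begin{enumerate}
\item[(B1)] The functor $X\mapsto X\otimes_UM(\mu)$ is an equivalence from Harish-Chandra bimodules with right infinitesimal character $\mu$ to the modules in Category $\OO$ whose weights differ from $\mu$ by integral weights. It matches the ideals of $U$ with infinitesimal character $\mu$ with the submodules of $M(\mu)$.
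\item[(B2)] If $\mu'$ is regular dominant and $\mu-\mu'$ is integral, translation is an equivalence between the categories of all $U$-modules with generalized infinitesimal characters $\mu'$ and $\mu$. It takes $L(\mu')$ to $L(\mu)$.
\end{enumerate}
By (B1), $J=\on{Ann}L(\mu)$ is the unique maximal ideal with infinitesimal character $\mu$, and $A=U/J$ corresponds to $L(\mu)$. Let $\sB$ be the category of Harish-Chandra bimodules killed on the right by $J$.

\begin{lemma}\label{l:bimod}
\begin{enumerate}
\item The category $\sB$ is semisimple. Each object is a summand of $F\otimes A$ for a finite dimensional module $F$, and so is projective as a right $A$-module.
\item For $X\in\sB$ we have $\sH_i(X)=0$ for $i>0$, and $\sH_0(X)$ is a projective object in the category of Whittaker right $A$-modules.
\item For any $A$-module $E$ we have $\sH_i(E)=\on{Tor}_i^A(\sH_0(A),E)$.
\item If $\Delta_\mu$ has more elements than the root system of $\fr_0$, then $\sH_0(A)=0$.
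\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every object is a quotient of some $F\otimes A$. By (B1), it suffices to see that $F\otimes L(\mu)$ is semisimple. By \eqref{e:char}, its character is the sum, over the weights $\nu$ of $F$, of $\sum_{w\in W_\mu}\on{sgn}(w)\on{ch}M(w(\mu+\nu))$. Each of these is zero or, up to sign, the character of a regular dominant simple module. So all composition factors are regular dominant. Such modules have no extensions in Category $\OO$, because their Verma covers are projective and have no other dominant composition factor.

(2) The vanishing is due to Ginzburg \cite[Section 4.4]{gi}. We recall the argument for $X=A$, as we need it for all good gradings. Give the Chevalley complex $A\otimes\wedge\fn$ its Kazhdan filtration. The associated graded is the Koszul complex which computes the derived restriction of $\gr A$ to $-f+\fr_{\geqslant0}$. The action map from the product of the adjoint group with $-f+\fr_{\geqslant0}$ to $\fr$ is smooth, as $[f,\fr_{\leqslant0}]=\fr_{<0}$. Since $\gr A$ is equivariant, the Koszul complex is exact in positive degrees.

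Thus for $i>0$ the induced filtration on the right $U$-module $\sH_i(A)$ has zero associated graded. It is a good filtration, since the Rees algebra of $U$ is Noetherian. Next, $\sH_i(A)$ is Whittaker, because right multiplication by $u+\psi(u)$ differs from the null-homotopic Lie derivative by the locally nilpotent operator $\ad u$. A good filtration on a Whittaker module is bounded below, since $U=U(\fn_\psi)U(\fr_{\leqslant0})$ and $\fr_{\leqslant0}$ has positive degrees. Hence $\sH_i(A)=0$.

The module $\sH_0(A)$ corepresents the functor $S\mapsto S^{\fn_\psi}$, so it is projective by (F1). Filtering $F$ by $\fn$-submodules with trivial quotients gives the assertions for $F\otimes A$, and hence for its summands.

(3) By (2), we have $Q\otimes_U^LA=\sH_0(A)$.

(4) The principal specialization of the numerator of \eqref{e:char} vanishes to order at least $|\Delta_\mu^+|$ at $1$. So $L(\mu)$ has Gelfand--Kirillov dimension at most $|\Delta^+(\fr)|-|\Delta^+_\mu|$. The associated variety of $J$ has twice the dimension of $L(\mu)$ \cite{jo}, and this is less than $\dim\fr-\dim\fr_0$, the dimension of the orbit of $f$. Being closed, conical and invariant, the variety misses $-f+\fr_{\geqslant0}$. The argument of (2) now applies to $i=0$.
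\end{proof}

\section{Spectral flow and wall crossing}\label{s:walls}

In this section we compare the reductions of highest weight modules attached to different alcoves. We fix a base point $y$.

\subsection{} Call a real root $a$ \emph{removable} if $\bar a(x)>0$, $a(y)\geqslant0$ and $\psi(e_a)=0$. The last condition is automatic if $a(y)>0$.

\begin{lemma}\label{l:acyclic}
If $a$ is removable and $e_a$ acts bijectively on a smooth module $M$, then $\Psi_y^\bullet(M)=0$.
\end{lemma}

\begin{proof}
The operator $T_a$ of \eqref{e:ehat} is locally nilpotent on $\Lambda_y\otimes F_y$. Indeed, if $a(y)>0$ it lowers the energy. If $a(y)=0$ it is bilinear in the fermions, has nonzero $\ft$-weight, and preserves the finite dimensional energy spaces. As $T_a$ commutes with $e_a$, the null-homotopic chain map $\hat e_a=e_a+T_a$ is invertible.
\end{proof}

\subsection{} We next describe the effect of crossing one wall on a simple module.

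\begin{lemma}\label{l:wall}
Let $D,D'$ be adjacent alcoves, separated by the root $a$, with $a(D)<0<a(D')$. Let $\lambda$ be regular dominant for $D$.
\begin{enumerate}
\item If $a$ is integral, then $s_a\lambda$ is regular dominant for $D'$, and $L_D(\lambda)\simeq L_{D'}(s_a\lambda)$.
\item Otherwise $\lambda$ is regular dominant for $D'$, and there is an exact sequence of smooth modules
\[
0\to L_D(\lambda)\to L_D(\lambda)[e_a^{-1}]\to L_{D'}(\lambda)\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The assertions about dominance are clear. Note that $-a$ is simple for $D$, and $\rho_{D'}=s_a\rho_D=\rho_D+\bar a$. Write $L=L_D(\lambda)$, and let $\mathfrak s$ be the copy of $\mathfrak{sl}_2$ generated by $e_{\pm a}$. In case (1), $L$ is $\mathfrak s$-integrable, so it is isomorphic to its twist by $s_a$.

In case (2), $L$ is a direct sum of Verma modules for $\mathfrak s$ with nonintegral highest weights, so $e_a$ acts injectively. The Ore localization $\tilde L=L[e_a^{-1}]$ is a smooth module, by the formula
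\begin{equation}\label{e:ore}
u\,e_a^{-n}=\sum_{j\geqslant0}\binom{n+j-1}{j}e_a^{-n-j}(\ad e_a)^j(u),\qquad u\in\g,
\end{equation}
in which the sum is finite. Let $v\in L$ be a highest weight vector. By \eqref{e:ore}, $e_a^{-1}v$ is killed by the nilradical of the minimal parabolic subalgebra containing $\mathfrak s$, and modulo $L$ it is killed by $e_a$. So it is a highest weight vector for $D'$ in $\tilde L/L$, of weight $\lambda-\rho_{D'}$.

It remains to see that $\tilde L/L$ is simple. Let $N\supsetneq L$ be a submodule of $\tilde L$. By the description of $L$ as an $\mathfrak s$-module, $N$ contains $e_a^{-1}m$ for some nonzero weight vector $m\in L$ killed by $e_{-a}$. By nonintegrality, $e_{-a}^ne_a^{-1}m$ is a nonzero multiple of $e_a^{-n-1}m$. Thus $m$ lies in $\bigcap_ne_a^nN$. This intersection is stable under $e_a^{-1}$, and under $\g$ by the version of \eqref{e:ore} with the factors in the opposite order. As it meets the simple module $L$, it equals $\tilde L$.
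\end{proof}

\subsection{} Combining the two lemmas along a minimal gallery, we obtain the following.

\begin{pro}\label{p:gallery}
Let $C,D$ be alcoves such that every real root with $a(C)<0<a(D)$ is removable. Let $\lambda$ be regular dominant for $C$, and let $n$ be the number of these roots which are not integral. Then there are isomorphisms of $\sW$-modules
\[
\Psi^i_y\big(L_C(\lambda)\big)\simeq\Psi_y^{i-n}\big(L_D(\lambda_D)\big).
\]
\end{pro}

\begin{proof}
A minimal gallery crosses the wall of each such root once, from the negative side, and crosses no others. The set of integral roots does not change along it. At an integral wall the module is unchanged. At a nonintegral wall, the middle term of the sequence in Lemma \ref{l:wall}(2) has no cohomology by Lemma \ref{l:acyclic}, so the connecting map is an isomorphism.
\end{proof}

\section{Positive energy modules}\label{s:pos}

\subsection{} Decompose $\g=\fu^-\oplus\fr\oplus\fu^+$ into creation, zero and annihilation modes. For a $U$-module $E$, let $\Ind E=U(\fu^-)\otimes E$ be the module induced from $\fr\oplus\fu^+$. Let $\Coind E=\bigoplus_s\on{Hom}(U(\fu^+)_{-s},E)$ be the graded module coinduced from $\fr\oplus\fu^-$. Here $E$ has energy zero. We write $L(E)$ for the image of the canonical map $\Ind E\to\Coind E$.

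If $M$ is graded by nonnegative energies, with $M_0=E$, then the energy zero part of $\sC(M)$ is the Chevalley complex $E\otimes\wedge\fn$. Its cohomology in degree $-i$ is $\sH_i(E)$.

Let $\Omega^-$ and $\Omega^+$ be the vector spaces with bases the ordered monomials in the creation modes, respectively the annihilation modes, of the $W^u$. They are finite dimensional in each energy. The following proposition is a version, valid for arbitrary $E$, of computations in \cite{kw04} and \cite{a11}.

\begin{pro}\label{p:verma}
For every $U$-module $E$, and all $i$ and $s$, the action maps
\[
\Omega^-_s\otimes\sH_i(E)\to\Psi_y^{-i}(\Ind E)_s,\qquad\Psi_y^{-i}(\Coind E)_s\to\on{Hom}\big(\Omega^+_{-s},\sH_i(E)\big)
\]
are bijective.
\end{pro}

\begin{proof}
Put $X=\sC(\Ind E)$, with energy zero part $X_0$. Let $\fc^+$ be the span of the creation modes $\varphi_a,\hat e_a$, and let $\fc^-$ be the span of the creation modes of the generators of $\sC^-$. Both are Lie superalgebras, by \eqref{e:ehat} and (K1).

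Filter $X$ by the PBW filtration of $U(\fu^-)$. On the associated graded, the creation modes of the $J^u$ and the $\hat e_a$ act as multiplication by a basis of $\fu^-$. It follows that multiplication
\[
U(\fc^+)\otimes U(\fc^-)\otimes X_0\to X
\]
is bijective. The subspace $X^-=U(\fc^-)X_0$ is stable under all modes of $\sC^-$, by (K1). Hence it is stable under $d$, by (K2), and $X=U(\fc^+)\otimes X^-$ as complexes. Since $\fc^+$ is acyclic, $U(\fc^+)$ has cohomology $\CC$. So $X^-\to X$ is a quasi-isomorphism.

Let $G_pX^-$ be spanned by the vectors $b_1\cdots b_rv$, where $v\in X_0$ and the $b_j$ are creation modes of generators of total conformal weight at most $p$. This filtration is finite in each energy, and $\gr X^-=S\otimes X_0$, where $S=\on{Sym}(\fc^-)$ is the supersymmetric algebra. A creation mode of a generator of weight $w$ sends $G_p$ to $G_{p+w}$, and acts on $\gr X^-$ by multiplication. Any other mode of it sends $G_p$ to $G_{p+w-1/2}$. To see this, commute the mode to the right using (K1), and note that it finally preserves or kills $X_0$.

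It follows that a mode of an element of $\sC^-$ of weight $w$ sends $G_p$ to $G_{p+w}$, and acts on $\gr X^-$ as multiplication by an element of $S$. We call this element its symbol. For a decomposable element, the symbol has no terms of polynomial degree less than two.

Therefore $d$ preserves the filtration, and $\gr X^-$ is the tensor product of the complex $X_0$ with $(S,D)$, for a derivation $D$. By (K2), $D=D_1+D_2$, where $D_2$ raises the polynomial degree and $D_1$ is induced by a differential on $\fc^-$. The cohomology of $(\fc^-,D_1)$ is the span of the creation modes of the $J^u$ with $u\in\fg^f$. By (K3), these are the linear terms of the symbols of the creation modes of the $W^u$, and those symbols are $D$-closed. The filtration of $S$ by polynomial degree is finite in each energy. So taking symbols gives a quasi-isomorphism $\Omega^-\to(S,D)$.

Thus the filtered chain map $\Omega^-\otimes X_0\to X^-$ is a quasi-isomorphism on associated graded complexes, and hence is a quasi-isomorphism. This proves the first assertion.

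For the second, let $X$ be the graded dual of $\sC(\Coind E)$, on which the modes and $d$ act on the right. It is freely generated over the annihilation modes by its energy zero part $(E\otimes\wedge\fn)^*$. The argument above used only this freeness and (K1)--(K3), and made no finiteness assumption on $X_0$. So it applies with left and right, and creation and annihilation, interchanged. It shows that the transpose of the second map is bijective.
\end{proof}

\subsection{}\label{ss:LV} We now relate the top component to the finite W-algebra.

\begin{lemma}\label{l:zero}
Each zero mode $w$ of $\sW$ acts on all the groups $\sH_i(E)$ through an element $o(w)\in\Wfin$. These elements generate $\Wfin$.
\end{lemma}

\begin{proof}
The mode $w$ acts on $E\otimes\wedge\fn$ by a chain map which is natural in $E$. Taking $E=U$, we get an endomorphism $o(w)$ of the right module $\sH_0(U)=Q$. An endomorphism of the universal $\delta$-functor $\sH_\bullet$ is determined by its effect on $\sH_0$, which gives the first claim.

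The space $\fr^f/\CC K$ has a basis consisting of the elements $ut^n$ of energy zero, where $u$ runs over our basis of $\fg^f$. Let $u\in\fg^f_{-j}$, and let $w$ be the corresponding zero mode of $W^u$. Move all annihilation modes in $w$ to the right. By (K1), each commutator lowers the total conformal weight of the generators involved. Hence $w$ acts on the top component as a polynomial in zero modes of the $J^v$, of weight at most $1+j$. By (K3), its part of weight $1+j$ is the zero mode of $J^u$ plus products of at least two factors.

On $E\otimes\wedge^0\fn$, the zero mode of $J^v$ acts as the corresponding element of $\fr_{\leqslant0}$ plus a scalar. So the Kazhdan symbol of $o(w)$ is $ut^n$ plus products of at least two factors. By (F2), these symbols generate $\gr\Wfin$.
\end{proof}

For a $\Wfin$-module $V$, we define $\bL(V)$ to be a $\sW$-module graded by nonnegative energies with the following properties. Its energy zero part is $V$, with zero modes acting through $o$. It is generated by $V$. Finally, it is cogenerated by $V$, meaning that each nonzero homogeneous vector is sent to a nonzero vector of $V$ by some product of modes.

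Such a module is unique. Indeed, it is obtained by inducing $V$ to the Lie algebra of modes of $\sW$ and dividing by the largest graded submodule with no energy zero part. Its existence, for the $V$ we need, is part of Theorem \ref{t:pos}.

Every nonzero submodule of $\bL(V)$ meets $V$: apply cogeneration to the component of largest energy of one of its vectors. Also, a $\Wfin$-submodule $V'\subset V$ generates a submodule with top component $V'$. So by Lemma \ref{l:zero}, $\bL(V)$ is simple if and only if $V$ is.

\subsection{} Let $A$ and $\sB$ be as in Section \ref{sss:bg}. Let $\sM$ be the category of $\g$-modules $M$ of level $k$ which are graded by nonnegative energies and carry a commuting right action of $A$, such that each $M_s$ lies in $\sB$. This category is abelian. For $X\in\sB$, placed in any nonnegative energy, it contains $\Ind X$ and $\Coind X$.

\begin{pro}\label{p:split}
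For $M\in\sM$ we have $\Psi^i_y(M)=0$ for $i\neq0$. Each $\Psi^0_y(M)_s$ is a projective object in the category of Whittaker right $A$-modules.
\end{pro}

\begin{proof}
Both claims hold for $\Ind X$ and $\Coind X$, by Proposition \ref{p:verma} and Lemma \ref{l:bimod}(2). In general, let $m$ be the least energy of $M$. We treat the part of energy $s$ by induction on $s-m$, the case $s<m$ being trivial.

The kernel and cokernel of $\Ind M_m\to M$ lie in $\sM$ and have energies greater than $m$. By induction and the long exact sequences, $\Psi^i_y(-)_s$ vanishes for $i>0$ on the image of this map, and then on $M$. The map $M\to\Coind M_m$ gives the vanishing for $i<0$ in the same way. Thus $\Psi^0_y$ is exact on $\sM$.

For projectivity we argue by the same induction. Let $N$ and $I$ be the kernel and image of $M\to\Coind M_m$. Then $\Psi^0_y(I)_s$ is the kernel of a surjection between projective objects, so it is projective. Finally $\Psi^0_y(M)_s$ is an extension of it by the projective object $\Psi^0_y(N)_s$.
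\end{proof}

\begin{theo}\label{t:pos}
For every $A$-module $E$ and every $i$, we have $\Psi_y^{-i}(L(E))\simeq\bL(\sH_i(E))$.
\end{theo}

\begin{proof}
Consider the maps $\Ind A\twoheadrightarrow L(A)\hookrightarrow\Coind A$ in $\sM$. In each energy they split as maps of bimodules, since $\sB$ is semisimple. Tensoring with $E$ therefore gives $\Ind E\twoheadrightarrow L(A)\otimes_AE\hookrightarrow\Coind E$. That is, $L(A)\otimes_AE=L(E)$.

For $M\in\sM$, the complex $\sC(M)_s$ is a bounded complex of projective right $A$-modules, by Lemma \ref{l:bimod}(1). Its cohomology lies in degree zero, by Proposition \ref{p:split}. So, naturally in $M$,
\[
\Psi_y^{-i}(M\otimes_AE)_s\simeq\on{Tor}_i^A\big(\Psi_y^0(M)_s,E\big).
\]
By Proposition \ref{p:split}, applied to $L(A)$ and to $\Coind A/L(A)$, the maps
\[
\Psi^0_y(\Ind A)_s\twoheadrightarrow\Psi^0_y(L(A))_s\hookrightarrow\Psi^0_y(\Coind A)_s
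\]
split as maps of right $A$-modules. Applying $\on{Tor}_i^A(-,E)$, we find that the natural maps of $\sW$-modules
\[
\Psi_y^{-i}(\Ind E)\to\Psi_y^{-i}(L(E))\to\Psi_y^{-i}(\Coind E)
\]
are respectively surjective and injective. All three modules have top component $\sH_i(E)$. By Proposition \ref{p:verma}, it generates the first and cogenerates the last.
\end{proof}

\subsection{} We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{t:main}]
The real roots with $a(C)<0<a(C')$ are the $R$ roots with $a(C)<0<a(y)$. They are removable by \eqref{e:compat}, and $R-\ell$ of them are not integral. By \eqref{e:shift} and Proposition \ref{p:gallery},
\[
\Psi^{-\ell-i}_{C,y}\big(L_C(\lambda)\big)\simeq\Psi_y^{R-\ell-i}\big(L_C(\lambda)\big)\simeq\Psi_y^{-i}\big(L_{C'}(\lambda_{C'})\big).
\]
As $y$ lies in the closure of $C'$, we have $L_{C'}(\lambda_{C'})=L(\bar L)$. The simple roots of $\fr$ are simple for $C'$, so $\rho_{C'}$ agrees on the coroots of $\fr$ with the $\rho$ of $\fr$. Hence $\bar L$ is a regular dominant simple module, and Theorem \ref{t:pos} applies.
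\end{proof}

\section{The Kac--Roan--Wakimoto conjecture}\label{s:krw}

In this section we first prove irreducibility under the integrality condition, and then construct the counterexamples.

\subsection{} We begin with the positive result.

\begin{proof}[Proof of Theorem \ref{t:simple}]
Write $\bar L=L(\mu)$. By \eqref{e:compat}, the Borel subalgebra of $\fr$ defined by $C'$ lies in $\fr_{\leqslant0}$. By assumption, $\Delta_\mu$ contains the roots of $\fr_0$. In case (1) it is strictly larger, so $\sH_\bullet(\bar L)=0$ by Lemma \ref{l:bimod}(3) and (4).

In case (2), $\Delta_\mu$ is the root system of $\fr_0$. By \eqref{e:char}, $\bar L=U\otimes_{U(\fr_{\leqslant0})}V$, where $V$ is the finite dimensional $\fr_0$-module of the statement. This is free over $U(\fn)$, so $\sH_0(\bar L)=V$ and the higher homology vanishes. By Theorem \ref{t:main}, it remains to show that $V$ is a simple $\Wfin$-module. By (F1), this is equivalent to the simplicity of $\bar L^\flat$.

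Subtracting multiples of fundamental weights from $\mu$, we obtain a weight $\mu'$ which equals $1$ on the simple coroots of $\fr_0$, with $\mu-\mu'$ integral. It is regular dominant, and $\sH_0(L(\mu'))$ is one dimensional. So $L(\mu')^\flat$ is simple.

For finite dimensional $F$ we have $(F\otimes E)^\flat=F^*\otimes E^\flat$, since $\fn$ acts nilpotently on $F$. The functor $E\mapsto E^\flat$ also commutes with projection to a generalized infinitesimal character. Hence $\bar L^\flat$ is the translation of $L(\mu')^\flat$, and it is simple by (B2) for right modules.
\end{proof}

\subsection{} We turn to the counterexamples. In the next two subsections, $\fm$ is a reductive Lie algebra with a good $\ZZ$-grading, and we write $\sH^\fm_i$ for the functors of Section \ref{ss:fin} attached to it.

\begin{pro}\label{p:small}
Suppose $[\fm,\fm]$ has type $B_2$, $G_2$ or $D_4$, and that $f$ is subregular, with its Dynkin grading. Then there are a Borel subalgebra $\fb_\fm\subset\fm_{\leqslant0}$, a Cartan subalgebra of $\fb_\fm\cap\fm_0$ and a positive root $\gamma$ with the following property. If $\Delta_\mu=\{\pm\gamma\}$ and $\langle\mu,\gamma^\vee\rangle=1$, then $\sH^\fm_i(L(\mu))=0$ for $i>0$, and $\sH_0^\fm(L(\mu))$ is finite dimensional and reducible.
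\end{pro}

\begin{proof}
For any Borel subalgebra of $\fm_{\leqslant0}$, exactly one simple root $\alpha$ is a root of $\fm_0$. It is the short root in types $B_2$ and $G_2$, and the central node in type $D_4$. The other simple roots $\beta$ are long and pairwise orthogonal. Write $z\in\fm_0$ and $z_\beta\in\fm_1$ for the lowering operators attached to $\alpha$ and $\beta$.

The element $f$ lies in the open orbit of $\fm_{-1}$ under the group with Lie algebra $\fm_0$. So $\psi$ restricts on the $\fm_0$-module generated by $z_\beta$ to a binary form, of degree $2$, $3$ or $1$ respectively, without repeated roots. Choosing the Borel subalgebra amounts to choosing a point of $\mathbb P^1$. We may therefore arrange either of the following.
\begin{enumerate}
\item[(a)] $\psi(z_\beta)\neq0$ for all $\beta$.
\item[(b)] $\psi(z_\beta)=0$ and $\psi([z,z_\beta])\neq0$, for one given $\beta$.
\end{enumerate}

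A Verma module is free over $U(\fm_{>0})$, and its $\sH^\fm_0$ is $\CC[z]$. If $\Delta_\mu=\{\pm\gamma\}$ and $\langle\mu,\gamma^\vee\rangle=1$, then by \eqref{e:char} $L(\mu)$ is the cokernel of an embedding $M(\mu-\gamma)\to M(\mu)$. This is given by a Shapovalov element $\theta$. Hence $\sH^\fm_1(L(\mu))$ and $\sH^\fm_0(L(\mu))$ are the kernel and cokernel of the linear map
\begin{equation}\label{e:ode}
\CC[z]\to\CC[z],\qquad z^j\mapsto\text{the class of }z^j\theta,
\end{equation}
and there is no other homology.

Choose $\fb_\fm$ as in (a). Let $\gamma$ be $\beta+2\alpha$ in type $B_2$, $\beta+3\alpha$ in type $G_2$, and the highest root in type $D_4$. It is long, and the coefficient $c$ of $\alpha$ in it is at least $2$. Write $\theta=\sum_{i\leqslant c}u_iz^i$ with $u_i\in U(\fm_{>0})$. For weight reasons $u_c$ is a multiple of a monomial in the $z_\beta$, and this multiple is nonzero by Shapovalov's theorem \cite[Section 4.12]{hu}. So \eqref{e:ode} sends $z^j$ to a polynomial of degree exactly $j+c$. It is therefore injective, with cokernel of dimension $c$.

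We claim that all composition factors of this cokernel are one dimensional. Put $J=\on{Ann}L(\mu)$ and $A=U(\fm)/J$. Take a second Borel subalgebra as in (b), and a Weyl conjugate $\mu'$ of $\mu$ with $\Delta_{\mu'}=\{\pm\beta\}$ and $\langle\mu',\beta^\vee\rangle=1$. Then $L(\mu')$ is regular dominant with the same infinitesimal character, so its annihilator is also $J$. For this module $\theta=z_\beta$. Thus \eqref{e:ode} kills $1$, and sends $z^j$ to a polynomial of degree exactly $j-1$ for $j\geqslant1$. So $\sH_1^\fm(L(\mu'))$ is one dimensional.

By (F1), the quotient $\sH^\fm_0(A)$ of $Q$ is $Q/IQ$ for an ideal $I$ of $\Wfin$. By Lemma \ref{l:bimod}(3), $I$ kills both $\sH^\fm_0(L(\mu))$ and $\sH^\fm_1(L(\mu'))$. The Whittaker module of a nonzero right $\Wfin/I$-module is killed by $J$, and has annihilator exactly $J$ by maximality. The claim now follows from (F3), applied to the dual modules.
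\end{proof}

\subsection{} Next we show that this reducibility persists under parabolic induction.

\begin{pro}\label{p:induce}
Let $\fr$ be as in Section \ref{ss:fin}, and let $\fp=\fm\oplus\mathfrak v$ be a parabolic subalgebra containing $f$, with graded Levi factor $\fm$ and graded nilradical $\mathfrak v$. Suppose the grading of $\fm$ is good for the image of $f$. Let $E$ be an $\fm$-module such that $\sH_i^\fm(E)=0$ for $i>0$, and $\sH_0^\fm(E)$ is finite dimensional and reducible. Then, for $n=\dim(\fn\cap\mathfrak v)$, the $\Wfin$-module $\sH_n(U\otimes_{U(\fp)}E)$ is nonzero and reducible.
\end{pro}

\begin{proof}
Let $E'$ be any $\fm$-module with $\sH_i^\fm(E')=0$ for $i>0$, and put $Y=U\otimes_{U(\fp)}E'$. We first construct a natural injection
\begin{equation}\label{e:inj}
\sH_0^\fm(E')\hookrightarrow\sH_n(Y).
\end{equation}

Let $\mathfrak v^-$ be the opposite nilradical. Choose a central element of $\fm$ whose eigenvalues on $\mathfrak v$ are positive integers. Use it to grade the Chevalley complex $Z=Y\otimes\wedge\fn$, with $E'$ in weight zero. Since $f\in\fp$, the character $\psi$ vanishes on $\fn\cap\mathfrak v$. So $\psi=\psi_0+\psi_1$, where $\psi_0$ is supported on $\fn\cap\fm$ and $\psi_1$ on $\fn\cap\mathfrak v^-$.

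The differential of $Z$ is the sum of the differential for $\psi_0$, which preserves weights, and contraction with $\psi_1$, which raises them. The weights are bounded above, and the top weight space
\[
Z^{\rm top}=E'\otimes\wedge(\fn\cap\fm)\otimes\wedge^n(\fn\cap\mathfrak v)
\]
is a subcomplex with $H_n(Z^{\rm top})=\sH_0^\fm(E')$. To obtain \eqref{e:inj}, it is enough to show that $H_{n+1}(Z/Z^{\rm top})=0$. Using the weight filtration, it suffices to see that
\[
H_i(\fn,Y\otimes\CC_{\psi_0})=0\qquad\text{for }i>n.
\]

The module $Y=U(\mathfrak v^-)\otimes E'$ is free over $U(\fn\cap\mathfrak v^-)$. Its coinvariants are the tensor product of $E'$ with a direct sum of finite dimensional nilpotent $(\fn\cap\fm)$-modules. So $Y\otimes\CC_{\psi_0}$ has no higher homology over the subalgebra $\fn\cap(\fm\oplus\mathfrak v^-)$. This subalgebra has codimension $n$ in the nilpotent algebra $\fn$, so it is joined to $\fn$ by a chain of $n$ inclusions of ideals of codimension one. The Hochschild--Serre spectral sequence now gives the vanishing.

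By (F1), $E^\flat$ has a proper nonzero submodule $S$. Put $E'=S^*$. By (F1) again, $\sH^\fm_i(E')=0$ for $i>0$, and the evaluation map $E\to E'$ induces on $\sH_0^\fm$ a map which is neither zero nor injective. By \eqref{e:inj} for $E$ and $E'$, the map of $\Wfin$-modules
\[
\sH_n(U\otimes_{U(\fp)}E)\to\sH_n(U\otimes_{U(\fp)}E')
\]
is also neither zero nor injective. Its kernel is the required submodule.
\end{proof}

\subsection{} The last ingredient is that the three cases of Proposition \ref{p:small} suffice.

\begin{lemma}\label{l:degen}
Let $f$ be a distinguished nilpotent element of a reductive Lie algebra $\fl$, with its Dynkin grading. If $f$ is not principal, it lies in a graded parabolic subalgebra whose graded Levi factor $\fm$, equipped with the image of $f$, is as in Proposition \ref{p:small}.
\end{lemma}

\begin{proof}
We may assume $\fl$ is simple, and we may pass to Levi factors in several steps. We use the Bala--Carter list of distinguished orbits and their weighted diagrams \cite[Sections 5.9 and 13.1]{ca}, in which the labels are $0$ and $2$. We number the simple roots as in Bourbaki.

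Any subdiagram defines a graded parabolic subalgebra containing $\fl_{<0}$. As the orbit of $f$ is open in $\fl_{-1}$, after conjugating this parabolic we may assume the image of $f$ is generic in $\fm_{-1}$. So whenever a labelled subdiagram is itself a weighted Dynkin diagram, we may pass to the corresponding orbit.

\emph{Types $A$, $C$, $F$, $G$.} In type $A$ there is nothing to prove, and in type $G_2$ we take $\fm=\fl$. In type $C$, the element $f$ has at least two Jordan blocks, all of even size. So the diagram has label $2$ on the long root and label $0$ on its neighbor. The non-principal distinguished diagrams of $F_4$ are $2202$, $0202$ and $0200$. In all these cases the double bond carries the subregular diagram of $B_2$.

\emph{Types $B$ and $D$.} More generally, let $f\in\mathfrak{so}_N$ have only odd Jordan blocks, and decompose $\CC^N$ as their orthogonal sum. The kernel of $f$ on a block of size at least $3$ is a graded isotropic line $I$. The sum of two blocks of size $1$ also contains such a line. The stabilizer of $I$ is a graded parabolic subalgebra containing $f$. Passing to $\mathfrak{so}(I^\perp/I)$ shortens the block by two, or deletes the two blocks, and the grading remains the Dynkin grading.

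In this way we reach the Jordan type $(3,1,1)$ if $N$ is odd, $f\neq0$, and there are at least three blocks. We reach $(5,3)$ if $N$ is even and the two largest blocks have sizes at least $5$ and $3$. These are the subregular types of $B_2$ and $D_4$. A non-principal distinguished element has distinct odd blocks, and satisfies one of these conditions.

\emph{Type $E$.} For $E_6(a_1)$, $E_7(a_1)$, $E_7(a_2)$, $E_8(a_1)$ and $E_8(a_2)$, the node $\alpha_4$ has label $0$ and its three neighbors have label $2$. This is the subregular diagram of $D_4$.

For all other non-principal distinguished orbits except $E_8(a_7)$, the node $\alpha_4$ has label $2$, its neighbors have label $0$, and some $\alpha_j$ with $j\geqslant6$ has label $2$. Take the least such $j$. The nodes $\alpha_2,\dots,\alpha_j$ form a subdiagram of type $D_{j-1}$. For $j=6,7,8$ it is the weighted diagram of the Jordan type $(5,3,1,1)$, $(5,3,3,1)$, $(5,3,3,3)$ respectively. The orthogonal case applies to these.

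Finally, $E_8(a_7)$ is the orbit of the element of type $(7,5,3,1)$ in $\mathfrak{so}_{16}\subset E_8$. Indeed, this element has $x=(3,2,2,1,1,1,0,0)$. So it is even, and counting weights in $\mathfrak{so}_{16}$ and in the half-spin module gives $\dim\fl_0=\dim\fl_1=20+20$. Thus it is distinguished, with orbit of dimension $208$, which identifies it. By the orthogonal case, it lies in a suitable parabolic subalgebra of $\mathfrak{so}_{16}$ with Levi factor of type $D_4$. A generic cocharacter defining that parabolic also defines one in $E_8$. The root system of its Levi factor is simply laced of rank four and contains $D_4$, so it equals $D_4$.
\end{proof}

\subsection{} It remains to lift these examples to admissible modules.

\begin{proof}[Proof of Theorem \ref{t:krw}]
That (2) implies (1) follows from Theorem \ref{t:simple} and Example \ref{e:plus}. Suppose (2) fails, so that $f$ is distinguished but not principal in $\fl$.

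Choose $\fp=\fm\oplus\mathfrak v\subset\fl$ as in Lemma \ref{l:degen}. Choose $\fb_\fm$, the Cartan subalgebra $\ft$ and the root $\gamma$ as in Proposition \ref{p:small}. Then $\fb=\fb_\fm\oplus\mathfrak v$ is a Borel subalgebra of $\fl$ which contains $f$. Fix $h_0\in\ft^f_\QQ$ with centralizer $\fl$. Order the roots of $\fg$ first by $x$, then by $h_0$, and then by $\fb\cap\fl_0$. This gives an adapted triangular decomposition.

Let $C$ and $y=x+\epsilon h_0$ be as in Example \ref{e:plus}. We transport $\fp$, $\fm$, $\fb$ and $\gamma$ to $\fr$ by means of $\alpha\mapsto\alpha-\alpha(x)\delta$. Let $D$ be the alcove with $y$ in its closure on which the roots of $\fb$ are positive.

We claim that each root $a$ with $a(C)<0<a(D)$ is removable. If $a(y)>0$, this follows from \eqref{e:compat}. Otherwise $a$ is a root of $\fb$ which is negative on $C$. The two alcoves order the roots of $\fr_0$ in the same way, so \eqref{e:compat} gives $\bar a(x)>0$. Moreover $\psi(e_a)=0$, because $f\in\fb$. This proves the claim.

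Choose a coweight $\eta$ such that $\pm\gamma$ are the only roots of $\fr$ vanishing at $\eta$. This is possible because a root is primitive in the root lattice. Let $q$ be a prime larger than $3$, $h^\vee$, and all $|a(\eta)|$ for roots $a$ of $\fr$. Set $k=-h^\vee+h^\vee/q$. The $\rho$-shifted vacuum weight at this level is admissible, its integral roots are those with $a(0)\in q\ZZ$, and it equals $1$ on all simple integral coroots \cite{kw89}, \cite[Section 1.1]{kw08}.

Translate this weight by $\eta$, and let $\lambda$ be the member of its integral Weyl group orbit which is regular dominant for $C$. Then $L_C(\lambda)$ is principal admissible, and the integral roots are those with $a(\eta)\in q\ZZ$. In particular, $\pm\gamma$ are the only integral roots vanishing at $y$. So $\gamma$ is a simple integral root for $D$, and $\langle\lambda_D,\gamma^\vee\rangle=1$.

Let $E$ be the simple $\fm$-module of highest weight $\lambda_D-\rho_D$. By \eqref{e:char}, $Y=U\otimes_{U(\fp)}E$ is the simple $\fr$-module with the same highest weight, and $L_D(\lambda_D)=L(Y)$. By Propositions \ref{p:small} and \ref{p:induce}, some $\sH_n(Y)$ is nonzero and reducible. By Proposition \ref{p:gallery} and Theorem \ref{t:pos}, the reducible module $\bL(\sH_n(Y))$ is one of the cohomology groups of the plus reduction of $L_C(\lambda)$.
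\end{proof}

\begin{ex}
For the subregular element of $G_2$ we have $\fm=\fl=\fg$. The admissible module constructed above has reduction in a single degree. Its top component is three dimensional, with three one dimensional composition factors.
\end{ex}

\end{document}
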